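\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{Spaces of bi-orderings and Higman's embedding theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every recursively presented bi-orderable group is shown to embed in a
finitely presented group to which all of its bi-orderings extend. For a
finitely generated group with solvable word problem, the nonempty sets of
bi-orderings that arise by restriction from a finitely presented overgroup
are shown to be exactly the symmetric, effectively closed sets. One
application is a finitely presented group containing all recursively
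presented bi-orderable groups, with all of their bi-orderings.
\end{abstract}

\maketitle

\section{Orderings and finite presentations}

A bi-ordering of a group $G$ is a linear order invariant under
multiplication on both sides. For $g_1,\dots,g_k\in G$, let
$U(g_1,\dots,g_k)$ be the set of bi-orderings in which every $g_i>1$. These
sets form a basis of a compact, totally disconnected topology on the set
$BiO(G)$ of all bi-orderings. It was introduced by Sikora \cite{Si}, who
proved that $BiO(\Z^n)$ is a Cantor set for $n>1$. His conjecture that the
same holds for free groups was settled in \cite{DM}.

If $G$ is a subgroup of $H$, let $BiO(G;H)$ be the set of bi-orderings of
$G$ that extend to bi-orderings of $H$. This is a continuous image of
$BiO(H)$, so it is closed. It is also \emph{symmetric}, meaning invariant
under reversal of orderings. We determine which sets arise when $H$ is
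finitely presented. The first issue is whether a nonempty set arises at all.
Call a group \emph{recursively presented} if it is given by finitely or
countably many generators and a recursively enumerable set of relators.

\begin{theorem}\label{higman}
Every recursively presented bi-orderable group $G$ is a subgroup of a
finitely presented group $H$ with $BiO(G;H)=BiO(G)$. If $G$ is finitely
generated and has solvable word problem, then $H$ can be chosen with
solvable word problem.
\end{theorem}

Finitely generated subgroups of finitely presented groups are recursively
presented. Hence \emph{a finitely generated group embeds in a finitely
presented bi-orderable group if and only if it is bi-orderable and
recursively presented.}

\begin{definition}
Let $G$ be finitely generated, with solvable word problem. A set
$C\subset BiO(G)$ is \emph{effectively closed} if its complement is the
union of the sets $U(g_1,\dots,g_k)$ over a recursively enumerable family of
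finite tuples.
\end{definition}

\begin{theorem}\label{closed}
Let $G$ be finitely generated, with solvable word problem, and let
$C\subset BiO(G)$ be nonempty. Then $C=BiO(G;H)$ for some finitely presented
group $H\supset G$ if and only if $C$ is symmetric and effectively closed.
\end{theorem}

Without orderings, Theorem \ref{higman} is due to Higman \cite{Hi} and, for
the word problem, to Clapham \cite{Cl}. Versions of Higman's theorem were
proved by Glass for lattice-ordered groups \cite{Gl}, and by Bludov and
Glass for left-orderable groups \cite{BG1}. As far as we know, the
bi-orderable case has remained open. The closest result is the construction
in \cite{BG2} of a finitely presented bi-orderable group with unsolvable
word problem. Theorem \ref{closed} is an analogue of Hochman's theorem
\cite{Ho}, which realizes effectively closed systems inside subshifts of
finite type, up to a factor map. It describes the image of $BiO(H)$; we do
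not determine the homeomorphism types of the spaces $BiO(H)$ themselves.

The difficulty in both theorems is that extensions and amalgams of
bi-orderable groups are seldom bi-orderable. For Theorem \ref{higman} we
apply Higman's rope trick twice. The first application gives a
left-orderable group. A Rips construction over that group provides the input
for which the second application gives a bi-orderable group. For Theorem
\ref{closed} we must also express, by a fixed equation, that given elements
do not all have the same sign. This is done in Section \ref{s:conj}.

\section{Extensions of orderings}

In what follows, ``ordered'' means bi-ordered, and embeddings of ordered
groups preserve the order. If $\Gamma$ is bi-orderable and $\chi$ is a
homomorphism from $\Gamma$ to an ordered group, we can compare elements by
their images and break ties by any bi-ordering of $\Gamma$. We call the
resulting bi-ordering a \emph{refinement} of $\chi$. Free products of
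bi-orderable groups are bi-orderable \cite{Vi}. Refining the map onto the
lexicographically ordered direct sum shows that any orderings of the factors
extend to the free product.

For a countable group $\Gamma$, let $\Gamma_b$ be its quotient by the
intersection of the kernels of all homomorphisms to bi-orderable groups.

\begin{lemma}\label{quotient}
(1) $\Gamma_b$ is bi-orderable. It is recursively presented if $\Gamma$ is.\\
(2) Let $(G,<)$ be an ordered group and $G\to\Gamma$ a homomorphism. Suppose
that some embedding of $(G,<)$ in an ordered group factors through
$G\to\Gamma$. Then $G$ embeds in $\Gamma_b$, and $<$ extends to $\Gamma_b$.
\end{lemma}

\begin{proof}
The group $\Gamma_b$ embeds in a countable product of ordered groups, which
can be ordered lexicographically. A word $w$ is trivial in $\Gamma_b$
exactly when $w=1$ follows from the relations of $\Gamma$ and the finitely
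many first-order axioms of ordered groups. By the completeness theorem, such
words are recursively enumerable. For (2), the given map from $\Gamma$
factors through $\Gamma_b$, and we refine it.
\end{proof}

For an ordered group $G$, consider the functions $\Z\to G$ that are trivial
at all sufficiently negative integers. Order them by their leftmost
nontrivial value. Let $W(G)$ be the semidirect product of this group with
the cyclic group generated by the shift $\sigma$, where
$(\sigma f\sigma^{-1})(n)=f(n-1)$. It is ordered lexicographically, and it
contains $G$ as the functions supported at $0$. The next lemma is due to
B.~H.~Neumann \cite{Ne}. We write $[x,y]=xyx^{-1}y^{-1}$.

\begin{lemma}\label{twogen}
Put $w_i(x,y)=[y^{-2^i}xy^{2^i},\,y^{-1}xy]$. For any elements
$g_1,g_2,\dots$ of an ordered group $G$, there are $x,y\in W(W(G))$ with
$w_i(x,y)=g_i$ for all $i\geq 1$.
\end{lemma}

\begin{proof}
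Let $f_i\in W(G)$ equal $g_i$ on $[0,\infty)$ and $1$ elsewhere, so that
$[f_i,\sigma]=g_i$. Let $y$ be the shift of $W(W(G))$. Define $x(1)=\sigma$,
$x(2^i)=f_i$ for $i\geq1$, and $x(n)=1$ otherwise. The equation
$2^j-2^i=2^k-1$ with $i\geq 1$ forces $k=0$ and $j=i$. So the supports of
the two entries of $w_i$ meet at most at $0$, where their values are $f_i$
and $\sigma$.
\end{proof}

A subgroup $A\subset\Gamma$ is \emph{relatively convex} if $\Gamma/A$
carries a $\Gamma$-invariant linear order; see \cite{ADS,Be}. We use three
properties.
\begin{itemize}
\item[(C1)] If $A$ is relatively convex in $B$, and $B$ in $\Gamma$, then so
is $A$ in $\Gamma$. Compare points first in $\Gamma/B$, and then within a
fibre of $\Gamma/A\to\Gamma/B$.
\item[(C2)] Preimages of relatively convex subgroups are relatively convex.
So is any normal subgroup with left-orderable quotient.
\item[(C3)] A retract $A$ of a bi-orderable group $\Gamma$ is relatively
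convex. Indeed, if $\Gamma=M\rtimes A$ then $\Gamma/A=M$, on which $M$ acts
by translation and $A$ by conjugation.
\end{itemize}

\begin{lemma}\label{magnus}
Let $\Gamma$ act by automorphisms on a free group $\Phi$, and by
order-preserving bijections on a linearly ordered set $E$. If the
abelianization $\Phi^{ab}$ embeds equivariantly in $\Z[E]$, then $\Gamma$
preserves a bi-ordering of $\Phi$.
\end{lemma}

\begin{proof}
The $k$-th lower central quotient of $\Phi$ embeds naturally in
$(\Phi^{ab})^{\otimes k}$ \cite[Ch.~5]{MKS}, and hence in $\Z[E^k]$. Order
$E^k$ lexicographically and $\Z[E^k]$ by leading coefficients. These orders
are $\Gamma$-invariant. The lower central series of $\Phi$ has trivial
intersection, so we can give each nontrivial element the sign of its image
in the first lower central quotient where it is nonzero.
\end{proof}

Let $\Phi(E)$ denote the free group with basis $\{t_e:e\in E\}$. For a
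subgroup $L\subset K$, put
$$K[L]=\langle K,t\mid [t,L]=1\rangle=\Phi(K/L)\rtimes K,
\qquad t_{kL}=ktk^{-1}.$$
If $K$ is left-orderable then so is $K[L]$, since left-orderability is
preserved by extensions. Lemma \ref{magnus} gives the following; compare
\cite{Be}.

\begin{corollary}\label{central}
If $K$ is bi-orderable and $L$ is relatively convex in $K$, then $K[L]$ is
bi-orderable.
\end{corollary}

\section{Finitely presented groups}

We recall Higman's rope trick \cite{Hi}, \cite[Ch.~IV \S7]{LS}. Let $G=F/N$,
with $F$ free of finite rank. Suppose that $F$ is a subgroup of a finitely
presented group $K$, and that $L\subset K$ is a finitely generated subgroup
with $F\cap L=N$. Put $K_1=K[L]$.

The subgroup $\langle F,t\rangle$ of $K_1$ is $\Phi(FL/L)\rtimes F=F[N]$.
The kernel of the $t$-exponent on $F[N]$ is the free product of the groups
$t^iFt^{-i}$, $i\in\Z$, amalgamated over $N$. In particular,
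$$D=\langle F,tFt^{-1}\rangle=F*_N tFt^{-1}.$$
Let $\varphi:D\to G$ be the quotient map on $F$ and the trivial map on
$tFt^{-1}$. Define the HNN extension
$$H(K,L)=\langle K_1\times G,\ s\mid sds^{-1}=d\,\varphi(d),\ d\in D\rangle.$$

\begin{proposition}\label{rope}
The group $H=H(K,L)$ is finitely presented and contains $G$. Moreover:\\
(1) If $K$ and $G$ are left-orderable, then so is $H$.\\
(2) If $K$ is bi-orderable, and $F$ and $L$ are relatively convex in $K$,
then every bi-ordering of $G$ extends to $H$.\\
(3) Suppose that $K$ has solvable word problem, and that membership in $F$,
in $L$ and in $FL$ is decidable. Then $H$ has solvable word problem, and
membership in $G$ is decidable.
\end{proposition}

\begin{proof}
Let $x_i$ be a basis of $F$, with images $\bar x_i$ in $G$. Consider the
finitely many relations of $K_1$, the relations saying that the $\bar x_i$
commute with the generators of $K_1$, and the relations
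$$sx_is^{-1}=x_i\bar x_i,\qquad [s,tx_it^{-1}]=1.$$
They imply the relations of $G$. Indeed, a word $n(x)\in N$ equals
$tn(x)t^{-1}$ and therefore commutes with $s$, while
$sn(x)s^{-1}=n(x)n(\bar x)$. Thus $H$ is finitely presented.

Let $M$ be the normal closure of $G$ in $H$. Then $H/M$ is the group
$K_2=K_1[D]$. Let $T$ be the Bass--Serre tree of $H$. The group $M$ acts on
$T$ with trivial edge stabilizers, and its vertex stabilizers are the
conjugates of $G$. The quotient $T/M$ is the Bass--Serre tree of $K_2$, with
vertex set $V=K_2/K_1$. Hence $M$ is a free product of conjugates $G_v$ of
$G$, one for each $v\in V$, and we may take $G_{v_0}=G$ at the base vertex.

(1) The groups $M$ and $K_2$ are left-orderable, so $H$ is too.

(2) By Corollary \ref{central}, $K_1$ is bi-orderable. We claim that $D$ is
relatively convex in $K_1$. Let $Z$ be the kernel of the $t$-exponent on
$F[N]$, and consider the chain
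$$D\subset Z\subset F[N]\subset\Phi(K/L)\rtimes F\subset K_1 .$$
The second and fourth inclusions are relatively convex by (C2). The first
has a retraction, which folds the copies $t^iFt^{-i}$ with $i\neq0,1$ onto
$F$. The third has a retraction, which kills the letters $t_e$ with
$e\notin FL/L$. The claim follows from (C3) and (C1).

Consequently $K_2$ is bi-orderable. Its retract $K_1$ is relatively convex,
so $V$ has a $K_2$-invariant order. Also $D$ is relatively convex in $K_2$,
by (C1).

Let $\Phi$ be the kernel of the map $M\to\bar M=\bigoplus_{v\in V}G_v$.
Conjugation by $H$ permutes the $M$-conjugacy classes of the groups $G_v$ as
$H$ permutes $V$. Therefore $\Phi$ is normal in $H$, and $H$ permutes the
summands of $\bar M$ in the same way. The stabilizer of $v_0$ is
$M(K_1\times G)$, and it acts on the summand $G$ by inner automorphisms. So
a given bi-ordering of $G$ is carried unambiguously to every summand, and
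the lexicographic order on $\bar M$ is $H$-invariant. Together with a
bi-ordering of $K_2$, this gives a bi-ordering of $\bar H=H/\Phi$ that
extends the given one on $G$.

It remains to find an $H$-invariant bi-ordering of $\Phi$. This group acts
freely on $T$. So it is free, and $\Phi^{ab}=H_1(T/\Phi)$ embeds
equivariantly in $\Z[E]$, where $E=\bar H/D$ is the edge set of $T/\Phi$.
The subgroup $\bar M\rtimes D$ of $\bar H$ is the preimage of $D\subset K_2$,
and it retracts onto $D$. By (C1)--(C3), $D$ is relatively convex in
$\bar H$. Now Lemma \ref{magnus} applies.

(3) The word problems in $G$ and in $K_1=\Phi(K/L)\rtimes K$ are solvable.
The identity $tft^{-1}=t_Lt_{fL}^{-1}f$ shows that $D$ consists of the
products $uf$, where $f\in F$ and $u$ is a reduced word of the form
$t_{e_1}t_{e_2}^{-1}\cdots t_{e_{2r-1}}t_{e_{2r}}^{-1}$ with all
$e_i\in FL/L$. So membership in $D$ is decidable, and $\varphi$ can be
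computed by searching for an expression in the generators of $D$. Membership
in both associated subgroups is thus decidable, and Britton's lemma gives
the conclusion.
\end{proof}

Besides Higman's theorem, we need the following results.
\begin{itemize}
\item[(OS)] A finitely generated group with solvable word problem embeds
quasi-isometrically in a finitely presented group with solvable word problem
\cite{OS}. Membership in the subgroup is then decidable.
\item[(HW)] For every finitely presented group $Q$, there are a finitely
presented group $\Gamma$ and an epimorphism $\Gamma\to Q$ with finitely
generated kernel, such that a finite-index subgroup of $\Gamma$ embeds in a
right-angled Artin group. This is the version of Rips's construction
\cite{Ri} due to Haglund and Wise \cite[\S10]{HW}.
\item[(DT)] Right-angled Artin groups are bi-orderable \cite{DT}.
\end{itemize}

The next lemma contains the left-orderable embedding theorem of \cite{BG1}.

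\begin{lemma}\label{left}
A finitely generated, recursively presented, left-orderable group $G$ embeds
in a finitely presented left-orderable group $Q$. If $G$ has solvable word
problem, we can arrange that the word problem in $Q$ and membership in $G$
are decidable.
\end{lemma}

\begin{proof}
Embed $G=F/N$ in a finitely presented group $P$, by Higman's theorem or, in
the second case, by (OS). Write $P$ as a quotient of a free group $F'$ of
finite rank, whose basis contains that of $F$. Following Mihailova
\cite{Mi}, put $K=F'\times F'$ and
$$L=\{(x,y)\in K: x=y\text{ in }P\}.$$
The group $L$ is generated by the diagonal and the finitely many pairs
$(r,1)$, where $r$ is a defining relator of $P$. Identify $F$ with
$F\times1$. Then $F\cap L=N$, and $FL$ consists of the pairs for which
$xy^{-1}$ represents an element of $G$. Take $Q=H(K,L)$ and apply parts (1)
and (3) of Proposition \ref{rope}.
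\end{proof}

\begin{proof}[Proof of Theorem \ref{higman}]
First we reduce to the finitely generated case. Suppose that $G$ has
generators $g_1,g_2,\dots$. Substituting $w_i(x,y)$ for $g_i$ in its
relators gives a recursively presented group on two generators. By Lemmas
\ref{twogen} and \ref{quotient}, the largest bi-orderable quotient of this
group is recursively presented and contains $G$, and all bi-orderings of $G$
extend to it.

So let $G=F/N$ be finitely generated. The restricted wreath product
$G\wr\Z$, with shift $\sigma$, is finitely generated, recursively presented
and left-orderable. Embed it in a group $Q$ by Lemma \ref{left}. By (HW) and
(DT), there is a finitely presented bi-orderable group $\Gamma_0$ that maps
onto a finite-index subgroup $Q_0$ of $Q$, with finitely generated kernel
$L_0$.

The group $Q_0$ contains a copy of $G$. To see this, choose a normal
subgroup of $Q$ of finite index $m$ contained in $Q_0$, and put
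$$\delta(g)=\prod_{i=0}^{m-1}\sigma^{mi}g\sigma^{-mi}.$$
The factors lie in different coordinates, so $\delta:G\to Q$ is an injective
homomorphism. In the quotient of order $m$, the image of $\delta(g)$ is that
of $g^m$, which is trivial. Thus $\delta(G)\subset Q_0$.

Lift the composite $F\to G\to Q_0$ to a homomorphism $\theta:F\to\Gamma_0$.
Put
$$K=\Gamma_0\times F,\qquad L=L_0\times F,$$
and embed $F$ in $K$ by $f\mapsto(\theta(f),f)$. Then $K$ is finitely
presented and bi-orderable, $L$ is finitely generated, and $F\cap L=N$. The
subgroup $F$ is a retract of $K$, and $K/L=Q_0$ is left-orderable. So both
$F$ and $L$ are relatively convex. By Proposition \ref{rope}(2), the group
$H=H(K,L)$ is as required.

Suppose now that $G$ has solvable word problem. Then so does $G\wr\Z$, and
membership of its elements in $\delta(G)$ is decidable. Choose $Q$ as in the
second part of Lemma \ref{left}. The word problem in $K$ is solvable,
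because $\Gamma_0$ lies in a right-angled Artin group. Hence membership in
the graph $F$ of $\theta$ is decidable. The sets $L$ and $FL$ are the
preimages of $1$ and $\delta(G)$ under $K\to Q$, so Proposition
\ref{rope}(3) applies.
\end{proof}

\section{Products of conjugates}\label{s:conj}

\begin{theorem}\label{link}
Let $a,b>1$ be elements of a countable ordered group $G$. Then $G$ embeds in
a countable ordered group in which a product of two conjugates of $a$ equals
a product of two conjugates of $b$.
\end{theorem}

We shall order homeomorphisms of the line by their behaviour at the top of
their supports. This idea goes back to Chehata \cite{Ch}. Dynamical
realizations of bi-orderings are used to order free products in
\cite{DM,Mu,AR}. Here it is convenient to specify the germs as abstract
data.

\begin{definition}
Let $\Gamma$ act on $\R$ by increasing homeomorphisms, with stabilizers
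$\Gamma_z$. A \emph{germ structure} is a family of subgroups
$N_z\subset\Gamma_z$, $z\in\R$, such that\\
(a) $gN_zg^{-1}=N_{gz}$ for all $g$ and $z$;\\
(b) for every $g$, the set $\{z:g\in N_z\}$ is open and contains all large
$z$.\\
The structure is \emph{ordered} if the groups $\Pi_z=\Gamma_z/N_z$ carry
bi-orderings that are preserved by the conjugation isomorphisms
$\Pi_z\to\Pi_{gz}$.
\end{definition}

To order a germ structure, it suffices to choose a bi-ordering of one
$\Pi_z$ in each orbit. We call $gN_z$ the \emph{germ} of $g$ at $z$, and
regard it as an arrow from $z$ to $gz$. By (a), the germs form a groupoid
with vertex groups $\Pi_z$.

A \emph{section} $\beta$ assigns to every $z$ a germ $\beta_z$ at $z$. We
require that it be given locally by elements of $\Gamma$, that it be trivial
for large $z$, and that it induce a homeomorphism of $\R$. Sections form a
group $[\Gamma]$, and every element of $\Gamma$ defines one. By (b), a
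nontrivial section $\beta$ has a largest point $c(\beta)$ at which its germ
is nontrivial. It fixes all points above $c(\beta)$, and hence also
$c(\beta)$. If the structure is ordered, we declare $\beta$ positive when
its germ in $\Pi_{c(\beta)}$ is positive.

This is a bi-ordering of $[\Gamma]$. Indeed, the product of positive
sections $\beta,\gamma$ is trivial above $\max(c(\beta),c(\gamma))$ and has
a positive germ at that point. Conjugation transports $c(\beta)$ and
preserves the sign of the germ there.

Write $g\ll h$ if $|g|^n<|h|$ for all $n$, where $|g|=\max(g,g^{-1})$.

\begin{lemma}\label{realize}
A nontrivial countable ordered group $G$ has an action on $\R$ and an
ordered germ structure for which $G\to[G]$ is an embedding of ordered
groups, and such that, for $g,h\neq1$:\\
(1) $g\in N_z$ if and only if $c(g)<z$, and $c(g)<c(h)$ if and only if
$g\ll h$;\\
(2) if $g>1$, then there are points $z$ with $gz>z$ arbitrarily close to
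$c(g)$, and also arbitrarily close to $-\infty$.\\
The ordering of $\Pi_z$ is the one induced from $G$.
\end{lemma}

\begin{proof}
Let $X$ be the linearly ordered set of Archimedean classes of nontrivial
elements. The group $G$ acts on it by conjugation. For $x\in X$, let
$G_{<x}$ be the convex subgroup consisting of $1$ and the elements of class
less than $x$. Let $\Omega$ be the disjoint union of the sets $G/G_{<x}$,
with $x$ running over representatives of the orbits in $X$. Map $\Omega$ to
$X$ by $hG_{<x}\mapsto hx$. The stabilizer of a point lying over $x'$ is
$G_{<x'}$.

Order $\Omega$ first by the image in $X$, and within a fibre by the order of
$G$. This order is $G$-invariant. An element $g>1$ of class $x$ fixes all
points lying over classes greater than $x$. It preserves the fibre over $x$
and moves each point of this fibre up, because $gh>h$ and $g\notin G_{<x}$.

Add one fixed point above $\Omega$. Below $\Omega$, add a decreasing
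sequence of copies of $G$, with the action by left translation. Replace
every point by a copy of $\Q$. The result is a countable dense order without
endpoints, so its Dedekind completion is $\R$, and the action extends.

Let $c_x\in\R$ be the supremum of the points arising from the fibre over
$x$. The map $x\mapsto c_x$ is equivariant and strictly increasing. Let
$N_z$ consist of $1$ and the elements whose class $x$ satisfies $c_x<z$.
This is a convex subgroup of $G$ fixing $z$, so $G_z/N_z$ inherits a
bi-ordering. We have $c(g)=c_x$ for $g$ of class $x$, and all the assertions
follow.
\end{proof}

\begin{lemma}\label{adjoin}
Suppose that $\Gamma$ has an ordered germ structure. Let $w$ be an
increasing homeomorphism of $\R$ that is the identity on $[r,\infty)$. Let
$\Gamma'=\Gamma*\langle t\rangle$ act on $\R$, with $t$ acting as $w$. Then
$\Gamma'$ has a germ structure in which $t$ has trivial germs on
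$(r,\infty)$, and whose groupoid is obtained from that of $\Gamma$ by freely
adjoining the germs of $t$ at the points $z\leq r$. The orderings of the
groups $\Pi_z$ extend to an ordering of this structure, and any such
extension makes $[\Gamma]\to[\Gamma']$ an embedding of ordered groups.
\end{lemma}

\begin{proof}
Let $N'_z$ be generated by the groups $gN_yg^{-1}$ with $gy=z$, and by the
elements $gtg^{-1}$ with $g^{-1}z>r$, where $g\in\Gamma'$. Condition (a) is
clear. An element of $N'_z$ is a finite product of such generators, each
subject to a condition that is open in $z$. This gives (b).

The action groupoid of $\Gamma'$ is obtained from that of $\Gamma$ by freely
adjoining an arrow $z\to wz$ for every $z$. Passing to germs kills the loops
in the groups $N_y$ and the new loops at the points $z>r$. This gives the
stated description of the groupoid. It follows that $\Pi'_z$ is the free
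product of a free group and of conjugates of the groups $\Pi_y$, where $y$
runs over representatives of the $\Gamma$-orbits in $\Gamma'z$. For one $z$
in each $\Gamma'$-orbit, extend the orderings of the factors to the free
product. The inclusions $\Pi_y\to\Pi'_y$ are then embeddings of ordered
groups, so neither $c(\beta)$ nor the sign of $\beta\in[\Gamma]$ changes.
\end{proof}

We first make $a$ and a conjugate of $b$ agree up to an infinitesimal.

\begin{lemma}\label{approx}
Under the hypotheses of Theorem \ref{link}, $G$ embeds in a countable
ordered group containing an element $t$ with $a^{-1}tbt^{-1}\ll a$.
\end{lemma}

\begin{proof}
Use the structure of Lemma \ref{realize}, and put $p=c(a)$, $q=c(b)$. Apply
Lemma \ref{adjoin} with $r>\max(p,q)$ and $w(q)=p$, and write
$G'=G*\langle t\rangle$. We shall modify the ordering of $\Pi'_p$.

Choose representatives for the $G$-orbits in $G'p$, in such a way that the
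orbits of $p$ and $q$ are represented by a subset $Y$ of $\{p,q\}$. For
$y\in Y$, the germs at $y$ of the elements that are trivial above $y$ form a
normal, convex, Archimedean subgroup $J_y$ of $\Pi_y$. By H\"older's theorem
we may regard $J_y$ as an ordered subgroup of $\R$. The group $\Pi_y$ then
acts on it by multiplication by positive numbers \cite[Ch.~IV]{Fu}. Extend
this action to $\R$, and put
$$B_y=(\R\rtimes\Pi_y)/\{(-j,j):j\in J_y\}.$$
This group contains $\Pi_y$ and the normal subgroup $\R$. Their intersection
is $J_y$, and $B_y/\R=\Pi_y/J_y$.

Let $B$ be the free product of the groups $B_y$, $y\in Y$, and the affine
group $\R\rtimes\R_{>0}$, amalgamated over $\R$. Then $B/\R$ is a free
product of ordered groups. Extend their orderings to $B/\R$, and order $B$
lexicographically. Each $\Pi_y\to B$, $y\in Y$, is an embedding of ordered
groups.

Define a functor $\chi$ from the groupoid of $G'$ on $G'p$ to $B$, as
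follows. On the $G$-orbit of $y\in Y$, choose an arrow from $y$ to every
point, and use these arrows to retract the groupoid of $G$ onto
$\Pi_y\subset B$. On the other $G$-orbits, let $\chi$ be trivial. The germ
of $a$ at $p$ and the germ of $b$ at $q$ are sent to positive elements of
$\R$. Send the germ of $t$ at $q$ to the dilation that carries the second of
these to the first, and send the other germs of $t$ to $1$. This is possible
because those germs were adjoined freely.

Order $\Pi'_p$ by refining $\chi$, with ties broken by the ordering from
Lemma \ref{adjoin}. On each free factor coming from $G$, the map $\chi$ is
either trivial or an embedding of ordered groups. So the new ordering still
extends the orderings of these factors.

Put $x=a^{-1}tbt^{-1}$. For every $n\in\Z$, the element $ax^n$ has trivial
germs above $p$, and $\chi$ sends its germ at $p$ to the same positive
element as the germ of $a$. Hence $ax^n>1$ for all $n$, that is, $x\ll a$.
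The image of $G'$ in $[G']$ is the required group.
\end{proof}

\begin{lemma}\label{up}
Let $u$ be an increasing homeomorphism of $\R$ that moves up points
arbitrarily close to $-\infty$. Suppose that $uz_0>z_0$ and that
$q=\lim u^nz_0$ is finite. Let $uz_0<r<q$. Then there is an increasing
homeomorphism $w$, equal to the identity on $[r,\infty)$, such that
$uwuw^{-1}$ moves up every point of $(-\infty,q)$.
\end{lemma}

\begin{proof}
Choose a sequence $s_0>s_1>\cdots$ tending to $-\infty$, with $s_1=z_0$ and
$us_{2k+1}=s_{2k}$ for all $k\geq 0$. Choose $w$ equal to the identity on
$[r,\infty)$ and satisfying $ws_i=s_{i+1}$ for all $i$. Then $uwuw^{-1}$
sends $s_{2k+2}$ to $s_{2k}$, so it moves up every point below $s_0$. Both
$u$ and $wuw^{-1}$ move up all points of $[s_0,q)$ and fix $q$, so their
product also moves these points up.
\end{proof}

\begin{proof}[Proof of Theorem \ref{link}]
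By Lemma \ref{approx}, we may enlarge $G$ and replace $b$ by a conjugate so
that $a^{-1}b\ll a$. Apply Lemma \ref{realize} to the enlarged group. The
germs of $a$ and $b$ agree on an interval $(r_0,\infty)$ with $r_0<c(a)$.
Choose $z_0>r_0$ with $az_0>z_0$. Put $q=\lim a^nz_0$, and fix
$r\in(az_0,q)$.

Lemma \ref{up}, applied to $a$ and to $b$, gives homeomorphisms $w$ and
$w'$. By Lemma \ref{adjoin}, adjoin elements $t$ and $t'$ acting as $w$ and
$w'$, with trivial germs on $(r,\infty)$. Call the resulting group $G'$, and
put
$$y=atat^{-1},\qquad y'=bt'bt'^{-1}.$$
Both elements fix $q$ and move up every point below $q$. Since $a$ and $b$
map $(r,\infty)$ into itself, $y$ and $y'$ have the same germs as $a^2$ on
that interval.

For $z\in\R$, choose $n\geq0$ with $y^nz>r$, and let $f_z$ be the germ of
$(y')^{-n}y^n$ at $z$. This does not depend on $n$, because $y$ and $y'$
have the same germs on $(r,\infty)$. One value of $n$ works on a whole
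neighbourhood of $z$, and $f_z$ is trivial for $z>r$. Exchanging $y$ and
$y'$ gives an inverse, so $f$ is a section. The definition gives $fy=y'f$ in
$[G']$. Thus $y'$ is a product of two conjugates of $a$, as well as of two
conjugates of $b$. Take the subgroup of $[G']$ generated by $f$ and the
image of $G'$.
\end{proof}

\begin{corollary}\label{equation}
Let $g_1,\dots,g_k$ be elements of a countable ordered group $G$, at least
one positive and at least one negative. Then the equation
\begin{equation}\label{eq}
\prod_{j=1}^4\prod_{i=1}^k x_{ij}\,g_i\,x_{ij}^{-1}=1
\end{equation}
has a solution $(x_{ij})$ in a countable ordered group containing $G$ as an
ordered subgroup.
\end{corollary}

\begin{proof}
In $W(G)$, conjugate the $g_i$ into distinct coordinates, with a positive
one leftmost. The product $a$ of these conjugates is positive. Placing a
negative one leftmost instead gives a negative product $d$. Apply Theorem
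\ref{link} to $a$ and $d^{-1}$ in the countable group
$\langle G,\sigma\rangle$. We obtain conjugates $a_1,a_2$ of $a$ and
$d_1,d_2$ of $d$ with $a_1a_2d_2d_1=1$, which is an instance of (\ref{eq}).
\end{proof}

\section{Effectively closed sets}

\begin{proof}[Proof of Theorem \ref{closed}]
Suppose that $C=BiO(G;H)$ with $H$ finitely presented. Then $C$ is closed
and symmetric, and $H$ is bi-orderable because $C\neq\emptyset$. By
refinement, $U(g_1,\dots,g_k)$ meets $C$ if and only if some homomorphism
from $H$ to an ordered group makes all the $g_i$ positive. So it misses $C$
if and only if the relations of $H$, the inequalities $g_i>1$ and the axioms
of ordered groups are inconsistent. Such tuples are recursively enumerable.
As $C$ is closed, the corresponding basic sets cover its complement.

Conversely, let $C$ be nonempty, symmetric and effectively closed. Take a
recursively enumerable family of tuples defining its complement. Using the
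solution of the word problem, discard the tuples that contain the identity;
they define empty sets. For each remaining tuple, adjoin new generators
$x_{ij}$ to $G$ and impose (\ref{eq}). This gives a recursively presented
group $\Gamma$.

Let $<$ belong to $C$. No tuple of the family is entirely positive for $<$.
Since $C$ is symmetric, none is entirely negative. Applying Corollary
\ref{equation} to the tuples in turn, and taking the union, we embed $(G,<)$
in an ordered group where all the equations are solved. This embedding
factors through $\Gamma$. By Lemma \ref{quotient}, $G$ embeds in $\Gamma_b$
and $C\subset BiO(G;\Gamma_b)$.

The reverse inclusion also holds. A product of conjugates of positive
elements is positive, so (\ref{eq}) prevents any tuple of the family from
being entirely positive in a bi-ordering of $\Gamma_b$. Finally, Theorem
\ref{higman} embeds $\Gamma_b$ in a finitely presented group $H$ to which
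all its bi-orderings extend. Then $BiO(G;H)=C$.
\end{proof}

A bi-ordering is \emph{computable} if the sign of a word can be determined
by an algorithm. This notion now has an algebraic description.

\begin{corollary}\label{computable}
Let $G$ be finitely generated, with solvable word problem. A bi-ordering of
$G$ is computable if and only if there is a finitely presented group
$H\supset G$ such that this ordering and its reverse are precisely the ones
that extend to $H$.
\end{corollary}

\begin{proof}
Assume $G\neq1$, and let $C$ consist of the ordering and its reverse. If the
ordering is computable, we can list the pairs $(g,h)$ with $g>1>h$. The sets
$U(g,h)$ cover exactly the complement of $C$, so Theorem \ref{closed} gives
$H$. Conversely, suppose that $H$ exists, and fix $g_0>1$. For $g\neq1$,
exactly one of $U(g_0,g)$ and $U(g_0,g^{-1})$ misses $C$. The enumeration in
the first paragraph of the preceding proof tells us which one, and this
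determines the sign of $g$.
\end{proof}

\section{Examples: $\Z\times\Z$ and $F_n$}

An irrational number $\alpha$ defines an ordering of $\Z^2$ in which $(m,n)$
is positive when $m+n\alpha>0$. This ordering is computable exactly when
$\alpha$ is a computable real number. By Corollary \ref{computable}, these
are exactly the irrational slopes that a finite presentation can force. For
instance, there is a finitely presented bi-orderable group with commuting
elements $a,b$ such that, in every bi-ordering with $a>1$, we have
$a^mb^n>1$ if and only if $m+n\pi>0$.

For a free group $F_n$, consider the standard bi-orderings of
\cite[\S2]{Si}, which are those obtained by ordering the lower central
quotients. They form a nonempty symmetric set. Its complement is the union
of the sets $U(g,(gh)^{-1})$, where $g\neq1$ and $h$ lies strictly deeper
than $g$ in the lower central series. The depth of an element can be read
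from its Magnus expansion, so this set of orderings is effectively closed.
Thus $F_n$ lies in a finitely presented group to which the standard
bi-orderings extend and no others do.

\section{Applications to universality and computability}

\begin{theorem}
There is a finitely presented bi-orderable group $H$ such that every
recursively presented bi-orderable group $G$ embeds in $H$ with
$BiO(G;H)=BiO(G)$.
\end{theorem}

\begin{proof}
Enumerate all recursive presentations, and let $\Gamma$ be the free product
of the groups they define. It is recursively presented and retracts onto
each factor. By Lemma \ref{quotient}, every bi-orderable factor embeds in
$\Gamma_b$, and all its bi-orderings extend to $\Gamma_b$. Apply Theorem
\ref{higman} to $\Gamma_b$.
\end{proof}

The orderings in this theorem need not be computable. In particular, every
finitely presented ordered group is an ordered subgroup of $H$ for a
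suitable point of $BiO(H)$. The group $H$ also contains $\Q$, and it
contains the recursively presented bi-orderable group with unsolvable word
problem constructed in \cite{Da}. This recovers the theorem of \cite{BG2}.

Answering a question of Downey and Kurtz, Darbinyan \cite{Da} also
constructed a two-generator bi-orderable group with solvable word problem
and no computable bi-ordering. Such examples can be finitely presented.

\begin{corollary}
There is a finitely presented group with solvable word problem whose space
of bi-orderings is nonempty and contains no computable point.
\end{corollary}

\begin{proof}
Apply the second part of Theorem \ref{higman} to Darbinyan's group. A
computable bi-ordering of the resulting group would restrict to a computable
bi-ordering of this finitely generated subgroup.
\end{proof}

\end{document}
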